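\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\lp}{\mathbf{l}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Q}{\mathtt{Q}}

\begin{document}

\title[Two-scale decay in asynchronous ballistic annihilation]{Persistence without a height function\\ and two-scale decay in asynchronous ballistic annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Particles on $\Z$ are assigned a direction, left or right, at random. Each jumps in its direction at rate one, and any two that meet annihilate. Ben-Naim, Redner and Krapivsky predicted in 1996 that the density decays like $t^{-3/4}$, faster than under ballistic or diffusive motion alone. We prove that, for every initial density, it is asymptotic to $\frac{\Gamma(1/4)}{2\pi^{3/2}}\,t^{-3/4}$, and that domains of like particles have mean length of order $t$. The proof identifies survival with records of the initial data read backwards. Since like particles also annihilate, these are not the records of any random walk. We show that they nevertheless obey an approximate Sparre Andersen factorization, with a polynomially small error.
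\end{abstract}

\maketitle

\section{Introduction}

Fix $\lambda\in(0,1]$. Let each site of $\Z$ independently hold an $\rr$ particle with probability $\lambda/2$, an $\lp$ particle with probability $\lambda/2$, and nothing otherwise. The $\rr$ particles travel to the right, the $\lp$ particles travel to the left, and any two that collide are removed. The basic quantity is the \emph{density} $\rho(t)$, the probability that a given site is occupied at time $t$.

In the classical version all particles move in unison at unit speed. The number of $\rr$ minus the number of $\lp$ particles in $[1,n]$ is then a random walk in $n$, the \emph{height function}, and a particle survives for as long as this walk stays on one side of a level. The fluctuation theory of Sparre Andersen \cite{SA} and Spitzer \cite{Sp} gives
\begin{equation}\label{eq:sync}
\rho(t)\sim\sqrt{\lambda/\pi}\;t^{-1/2};
\end{equation}
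see \cite{EF,BF}. The same system describes the interfaces of the 3-color cyclic cellular automaton \cite{Fi}. Lyu and Sivakoff \cite{LS} treated height functions with correlated increments. They observed that survival is the event that the time-reversed walk sets a record. Summing over records produces a macroscopic quantity, the expected maximum, from which a Tauberian theorem recovers the sharp asymptotics. Related arguments appear in \cite{Mo,AGP}.

The picture changes when each particle jumps at the times of its own Poisson clock, because like particles can now catch up and annihilate. Ben-Naim, Redner and Krapivsky \cite{BRK} predicted, by a scaling argument supported by simulations, that
\begin{equation}\label{eq:BRK}
\rho(t)\asymp t^{-3/4},
\end{equation}
while domains of like particles grow linearly in $t$. The exponent is striking, since ballistic motion alone and diffusive motion alone \cite{Ar} both give $1/2$. For later work in physics see \cite{BLL} and the review \cite{BL}. The only rigorous upper bound we know of is $\rho(t)=O(t^{-1/2})$, which follows by comparison with coalescing random walks. The obstacle is that a collision of like particles changes the height function, so survival is no longer a first passage event for a walk.

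In this paper we prove \eqref{eq:BRK} and find the constant. We keep the duality of \cite{LS} between survival and backward records, but define records through the particle dynamics. In place of the expected maximum we use the expected position of the last record. Reflection symmetry determines this position up to an error term, and the main work is to show that the error is small.

We turn to the precise setting. Give each site two independent rate-one Poisson processes, of \emph{right arrows} and \emph{left arrows}. An $\rr$ particle at $x$ jumps to $x+1$ at each right arrow of $x$, and an $\lp$ particle jumps to $x-1$ at each left arrow. A particle that lands on an occupied site is removed together with the occupant. The process is well defined, because in a bounded time interval the edges crossed by no arrow cut $\Z$ into finite pieces. The \emph{system on} an interval $I$ is the process that uses the same arrows but starts only with the particles in $I$.

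Let $X_x(t)$ be the path from $x$ that follows the right arrows, and $Y_x(t)$ the path that follows the left arrows. Paths of the same kind are ordered, and coalesce when they meet. For $x<y$ let $\mu(x,y)$ be the first time at which $X_x=Y_y$. An $\lp$ particle from $y$ \emph{hits} $X_x$, at time $\mu(x,y)$, if it is still present just before that time. Likewise an $\rr$ particle from $x$ may hit $Y_y$.

Call an interval $I$ with left endpoint $a$ \emph{$t$-positive} if $a$ initially holds an $\rr$ particle and, in the system on $I$, the path $X_a$ is not hit during $[0,t]$. Call it \emph{positive} if this holds with $t=\infty$. \emph{Negative} intervals are the mirror images, and the empty interval is both positive and negative. Prefixes and suffixes of an interval are its initial and final subintervals. Set
\begin{align*}
p_n&=\PP([1,n]\text{ is positive}),\\
g_n&=\PP([1,n]\text{ has no nonempty positive suffix}),
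\end{align*}
with generating functions $\tilde p(u)=\sum_{n\ge0}p_nu^n$ and $\tilde g(u)=\sum_{n\ge0}g_nu^n$. The positive suffixes are our backward records.

Let $\Lambda$ be independent of everything else, with $\PP(\Lambda=n)=(1-u)u^n$ for $n\ge 0$. Let $V$ be the length of the longest positive suffix of $[1,\Lambda]$, and $V'$ the length of its longest negative prefix. The \emph{defect}
\[
\Delta=\Lambda-V-V'
\]
measures how far these two pieces are from partitioning $[1,\Lambda]$.

\begin{mainthm}\label{thm:key}
For $u\in(0,1)$ the following hold.
\begin{itemize}
\item[(i)] $\displaystyle \tilde p(u)\tilde g(u)=\frac1{1-u}$ \ and \ $\displaystyle \frac{u\tilde p'(u)}{\tilde p(u)}=\EE V=\frac{\EE\Lambda-\EE\Delta}{2}$.
\item[(ii)] There are $C,\delta>0$, depending only on $\lambda$, such that $\EE|\Delta|\le C(1-u)^{\delta-1}$.
\end{itemize}
\end{mainthm}

Define the set of \emph{potential survivors} and the \emph{survival probability} by
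\[
\cS_t=\{x\in\Z:\ [x,\infty)\text{ is $t$-positive}\},\qquad \Q(t)=\PP(0\in\cS_t).
\]
Theorem \ref{thm:key} shows that the Sparre Andersen exponent $1/2$ persists without a height function.

\begin{mainthm}\label{thm:survival}
There is $\kappa=\kappa(\lambda)\in(0,\infty)$ such that
\[
g_n\sim\frac{1}{\kappa\sqrt{\pi n}}\qquad\text{and}\qquad \Q(t)\sim\frac{\kappa}{\sqrt{2\pi t}}.
\]
\end{mainthm}

We do not know $\kappa$, but it cancels from the density. Let $\omega(t)$ be the probability that at time $t$ the origin holds an $\lp$ particle and the next particle to its right is an $\rr$. The mean length of a domain of like particles is then $1/(2\omega(t))$.

\begin{mainthm}\label{thm:density}
For every $\lambda\in(0,1]$, as $t\to\infty$,
\[
\rho(t)\sim\frac{\Gamma(1/4)}{2\pi^{3/2}}\;t^{-3/4}\qquad\text{and}\qquad \omega(t)\asymp t^{-1}.
\]
\end{mainthm}

The exponent arises much as \cite{BRK} anticipated. A given site is the position at time $t$ of some right path with probability of order $t^{-1/2}$. The paths that end there come from an interval of length of order $t^{1/2}$, and such an interval contains a potential survivor with probability of order $t^{-1/4}$.

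Section \ref{sec:proof} contains the proofs of Theorems \ref{thm:key} and \ref{thm:survival}. Section \ref{sec:comp} gives two examples and computes the quantities that enter the constant. In Section \ref{sec:app} we deduce Theorem \ref{thm:density}.

\section{Proof of main results}\label{sec:proof}

Constants $c,C$ depend only on $\lambda$ and may change from line to line. The \emph{letter} at a site is its initial state together with its arrows, so the letters are i.i.d. Each statement about $\rr$ particles has a mirror image for $\lp$ particles, which we use freely. We start with the deterministic facts that replace the height function.

\begin{lemma}\label{lem:key}
Let $t\in(0,\infty]$.
\begin{itemize}
\item[(i)] The particles present strictly to the right of $X_x$, at all times, are determined by the initial states at sites $y>x$ and the arrows on or to the right of $X_x$. Hence so are the hits on $X_x$.
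\item[(ii)] Whether an interval is $t$-positive depends only on its letters. If $J$ is $t$-positive and $I$ is a finite interval immediately to its left, then $I\cup J$ is $t$-positive if and only if $I$ is.
\item[(iii)] In the system on $I$, call the $\rr$ particle from $x$ \emph{free} if $X_x$ is not hit during $[0,t]$; equivalently, if $I\cap[x,\infty)$ is $t$-positive. Every $\rr$ particle present at time $t$ is free. Up to time $t$, free particles are removed only by each other.
\item[(iv)] If $K$ particles are deleted from the initial configuration, then at every time the set of living particles changes by at most $K$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider the arrows one at a time. An arrow with both ends strictly to the right of $X_x$ involves only that region, and an arrow with neither end there does not affect it. A right arrow at $X_x$ removes the site $X_x+1$ from the region, whatever happens at that site. A left arrow at $X_x+1$ takes an $\lp$ particle out of the region, whether or not it is annihilated on landing. Finally, just before $\mu(x,y)$ the path $Y_y$ is still in the region.

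(ii) In the system on $[a,b]$, a particle that leaves $[a,b]$ never influences it again, and all hits on $X_a$ occur inside it. This gives the first claim. Now let $I=[a,b]$ and let $J$ start at $b+1$. By (i), $X_{b+1}$ is not hit during $[0,t]$ in the system on $I\cup J$. So up to time $t$ no particle from $J$ jumps to a site in $(-\infty,b]$, and none hits $X_a\le X_{b+1}$. The $\lp$ particles from $I$ therefore evolve as in the system on $I$.

(iii) The equivalence follows from (i). If $X_x$ is hit while the particle from $x$ is present, then that particle is removed. Conversely, its removal by an $\lp$ particle is a hit. Suppose that a free particle from $x$ collides with the $\rr$ particle from $x'$. Then $X_{x'}$ was not hit before the collision, and it coincides with $X_x$ afterwards. So the particle from $x'$ is free too.

(iv) At a given arrow, let $A_1,A_2$ be the sets of particles involved in the two systems, namely the one that jumps and the one at the target site, if they exist. A set of size two is removed and a smaller set is kept. The only case to check is $|A_1|=2>|A_2|$. There the contribution to the symmetric difference is at least $2-|A_2|$ before the arrow and $|A_2|\le 2-|A_2|$ after it.
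\end{proof}

Part (iv) is the familiar tracer principle for annihilating systems; see \cite{CRS}.

By (ii), the lengths of the positive suffixes of $(-\infty,0]$ form a renewal process. Its step $\xi$ satisfies $\PP(\xi>n)=g_n$, and we write $g_s=\PP(\xi>s)$ for real $s$. In particular, if $V_n$ is the length of the longest positive suffix of $[1,n]$, then
\begin{equation}\label{eq:last}
\PP(V_n=k)=p_k\,g_{n-k},\qquad 0\le k\le n.
\end{equation}
The same renewal process describes the negative prefixes of $[1,\infty)$.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:key}(i).} Summing \eqref{eq:last} over $k$ gives $\tilde p\tilde g=1/(1-u)$. It follows that $\PP(V=k)=p_ku^k/\tilde p(u)$, so $\EE V=u\tilde p'/\tilde p$. By reflection, $\EE V'=\EE V$. $\blacksquare$
\medskip

Write $u=1-1/N$ and $\Phi(N)=\tilde p(1-1/N)$. Since $\EE\Lambda=N-1$, we have shown that
\begin{equation}\label{eq:index}
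\frac{d\log\Phi}{d\log N}=\frac{\EE V}{\EE\Lambda}=\frac12-\frac{\EE\Delta}{2(N-1)}.
\end{equation}
We shall pass from generating functions to coefficients with the following case of Karamata's theorem.

\begin{theorem}[{\cite[Theorem XIII.5.5]{Fe}}]\label{thm:taub}
Let $a_n\ge0$ and $\sum a_nu^n\sim A(1-u)^{-1/2}$ as $u\uparrow1$, where $A>0$. Then $\sum_{k\le n}a_k\sim2A\sqrt{n/\pi}$. If $(a_n)$ is monotone, then $a_n\sim A/\sqrt{\pi n}$.
\end{theorem}

Given a large scale $T$, a quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. By Poisson tail bounds, for each $\varepsilon>0$, w.o.p.
\begin{equation}\label{eq:fluct}
|X_x(s)-x-s|+|Y_x(s)-x+s|\le T^{\varepsilon}(1+\sqrt s)\qquad\text{for all } s\le T,\ |x|\le T^2.
\end{equation}
In this range, then, paths of the same kind that start more than $T^{0.55}$ apart are distinct at time $T$. Also, $\mu(x,y)$ is within $T^{0.55}$ of $(y-x)/2$ whenever $0<y-x\le3T/2$.

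The first step towards Theorem \ref{thm:key}(ii) is a crude estimate, which comes from the conservation of parity.

\begin{lemma}\label{lem:crude}
There is $\gamma\in(0,1/2)$ such that for $2\le m\le n$,
\[
c\,(m/n)^{1-\gamma}\le \frac{g_n}{g_m}\le C(m/n)^{\gamma},\qquad \sum_{k\le n}g_k\le Cng_n,\qquad \Phi(n)\le \frac{C}{g_n}.
\]
\end{lemma}

\begin{proof}
Let $n$ be large and odd, and consider the system on $[1,n]$. Every particle is either removed in a collision inside $[1,n]$ or eventually \emph{escapes} by jumping out. Call an escape \emph{early} if it occurs by time $n/10$, and \emph{late} otherwise.

Let $m=\lfloor n/3\rfloor$. Let $e_+$ be the number of particles initially on the last $m$ sites, plus the number of early escapes to the right in the system on those sites. Define $e_-$ symmetrically, and let $e_0$ be the number of particles initially on the middle $n-2m$ sites. These three variables are independent. By Lemma \ref{lem:key}(i) and \eqref{eq:fluct}, the early escapes counted in $e_\pm$ are w.o.p.\ those of the system on $[1,n]$. So the number of late escapes has the parity of $e_-+e_0+e_+$.

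Since $e_+$ and $e_-$ have the same law, their sum is even with probability at least $1/2$. Since $n-2m$ is odd, $e_0$ is odd with probability at least $\min(\lambda,1/2)$. Thus a late escape occurs with probability at least $c$. By symmetry and \eqref{eq:fluct}, with probability at least $c$ an $\rr$ particle from some $x\le 19n/20$ escapes.

On this event $[x,n]$ is positive, so $V_n\ge n/20$. The particle also hits $Y_y$ for every $y\in(x,n]$, so every negative prefix is shorter than $19n/20$. The longest negative prefix has the law of $V_n$, and hence $cn\le\EE V_n\le(1-c)n$ for large odd $n$.

It follows that $\EE V/\EE\Lambda\in[\gamma,1-\gamma]$ for some $\gamma\in(0,1/2)$ and all large $N$. By \eqref{eq:index}, the logarithmic derivatives of $\Phi(N)$ and of $\Psi(N)=N/\Phi(N)=\tilde g(1-1/N)$ both lie in $[\gamma,1-\gamma]$. Monotonicity of $g$ gives $ng_n\le\sum_{k\le n}g_k\le C\Psi(n)$. In the other direction,
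\[
K^\gamma\Psi(n)\le\Psi(Kn)\le C\Psi(n)+Kng_n,
\]
and a large constant $K$ yields $ng_n\ge c\Psi(n)$. So $g_n\asymp1/\Phi(n)$, and all the claims follow.
\end{proof}

Next we show that a long positive or negative interval emits many particles. Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$, with partial sums $R_i$. For a scale $n$, call a step \emph{long} if it exceeds $n^{0.6}$. A \emph{flock} is the set of renewal points $R_i$ lying between two consecutive long steps.

\begin{lemma}\label{lem:flock}
Let $j=\lceil n^{\gamma/10}\rceil$. With probability at least $1-Cn^{-\gamma/10}$, the first $j+1$ long steps end within distance $n^{0.8}$ of the origin, and at least $j/3$ of the $j$ flocks between them have odd cardinality.
\end{lemma}

\begin{proof}
Put $w=n^{0.6}$ and $\ell=n^{0.8}$. The flock sizes are i.i.d.\ geometric on $\{1,2,\dots\}$, so each is odd with probability $1/(2-g_w)\ge1/2$. The second condition therefore fails with probability at most $e^{-cj}$. By the inequality of Markov, Wald's identity and Lemma \ref{lem:crude}, the first fails with probability at most
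\[
\frac{j+1}{g_w}\cdot\frac{\EE\min(\xi,\ell)}{\ell}\le Cj\,\frac{g_\ell}{g_w}\le Cj\,n^{-\gamma/5}.\qedhere
\]
\end{proof}

When the renewal points are the starting sites of the free particles, different flocks are w.o.p.\ too far apart to interact before time $n^{1.01}$. By Lemma \ref{lem:key}(iii), each odd flock then still has a living member at that time.

We also need to know that coalescing paths are sparse.

\begin{lemma}\label{lem:coal}
Fix $\varepsilon>0$.
\begin{itemize}
\item[(i)] Let $1\le s\le T$, and let $I$ be an interval of at most $T^\varepsilon\sqrt s$ sites. W.o.p., the paths $Y_x$, $x\in I$, occupy at most $T^{2\varepsilon}$ sites at time $s$.
\item[(ii)] W.o.p., there are at most $T^\varepsilon$ times in $[0,T]$ at which $Y_0$ merges with some $Y_x$, $x<0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that the paths occupy at least $2j$ sites. Then $Y_x(s)\ne Y_{x+1}(s)$ for at least $2j-1$ values of $x$. Keeping every other such value gives $j$ adjacent pairs whose $2j$ paths are all distinct at time $s$. Paths move independently until they meet, so for given pairs this has probability at most $(C/\sqrt s)^j$. The union bound $\binom{|I|}{j}(C/\sqrt s)^j\le(CT^\varepsilon/j)^j$ is negligible for $j=\lfloor T^{2\varepsilon}/2\rfloor$.

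(ii) By \eqref{eq:fluct}, the paths that merge with $Y_0$ during $(s,2s]$ start within $T^{\varepsilon/4}\sqrt s$ of the origin. By (i) they occupy at most $T^{\varepsilon/2}$ sites at time $s$, which bounds the number of merging times in $(s,2s]$. Sum over dyadic $s\ge1$. The interval $[0,1]$ contributes at most $T^{\varepsilon/4}$.
\end{proof}

Call an interval \emph{balanced} if it has neither a nonempty positive suffix nor a nonempty negative prefix, and let $b_k=\PP([1,k]\text{ is balanced})$. Looking at the two halves of the interval separately gives $b_k\le Cg_k^2$. The next lemma gains a power on this bound, and is the heart of the proof.

\begin{lemma}\label{lem:balanced}
For $n\ge1$, \ $\displaystyle\sum_{n\le k<2n}b_k\le Cn^{1-\gamma/5}g_n^2$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Put $\ell=\lfloor n^{0.8}\rfloor$ and $T=2n$. Let $\tau$ be the length of the shortest nonempty negative prefix of $[1,\infty)$, so that $\PP(\tau>k)=g_k$. For $n\le k<2n$, let $F_k$ be the event of Lemma \ref{lem:flock} for the renewal process of negative prefixes of $(k,\infty)$. It depends only on the letters to the right of $k$, and $\PP(F_k)\ge1/2$. We claim that w.o.p.
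\begin{equation}\label{eq:escape}
[1,k]\text{ is balanced and $F_k$ occurs}\quad\Longrightarrow\quad k<\tau\le k+\ell.
\end{equation}

Assume the left side. Then $\tau>k$ by definition. Say that a particle from $[1,k]$ \emph{arrives} if it starts at $k$, or if its path first meets $Y_k$ by time $T$ and it is present just before that moment. By Lemma \ref{lem:key}(i), the same particles arrive in the systems on $[1,k]$ and on $[1,k+\ell]$. We count them in the former.

Distinct $\lp$ particles arrive at distinct times, so by Lemma \ref{lem:coal}(ii) at most $n^{\gamma/20}$ of them arrive, w.o.p. Suppose that the $\rr$ particle from $x<k$ arrives. Since $[x,k]$ is not positive, $X_x$ is hit at some time no later than $\mu(x,k)$. The particle is present until $\mu(x,k)$, so the hit occurs exactly then, and it removes an $\lp$ particle lying on $Y_k$. That particle has arrived, and it is a different one for each $x$. Counting a possible $\rr$ particle at $k$, at most $2n^{\gamma/20}+1$ particles arrive in total.

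Up to time $T$, the particles from $[1,k]$ that do not arrive collide only with each other. Deleting them has no effect on the others. What remains is the system on $(k,k+\ell]$ with at most $2n^{\gamma/20}+1$ particles added. On $F_k$, the system on $(k,k+\ell]$ has w.o.p.\ at least $n^{\gamma/10}/3$ living $\lp$ particles at time $T$, one from each odd flock. By Lemma \ref{lem:key}(iv), one of them, say from $y$, is also alive at time $T$ in the system on $[1,k+\ell]$. All meeting times between sites of $[1,3n]$ are less than $T$, w.o.p. Hence $Y_y$ is never hit and $[1,y]$ is negative. This proves \eqref{eq:escape}.

Now divide $[n,2n)$ into consecutive windows of $\ell$ sites, the last possibly shorter. Let $k_i$ be the first $k$ in the $i$th window for which $[1,k]$ is balanced, if there is one. The event $\{k_i=k\}$ depends only on the letters in $[1,k]$, so it is independent of $F_k$. By \eqref{eq:escape}, and since a given value of $\tau$ is compatible with at most three windows,
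\[
\sum_i\PP(k_i\text{ exists})\le6\,\PP(\tau>n)+\text{a negligible term}\le Cg_n.
\]
If $[1,k']$ is balanced and $k'\ge k_i$, then $(k_i,k']$ has no nonempty positive suffix. Given $k_i$, this has probability $g_{k'-k_i}$. Therefore, by Lemma \ref{lem:crude},
\[
\sum_{n\le k<2n}b_k\le Cg_n\sum_{m\le\ell}g_m\le Cg_n\,\ell g_\ell\le Cg_n\,(\ell/n)^\gamma\,ng_n.\qedhere
\]
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:key}(ii).} Let $u=1-1/N$, with $N$ large. We bound the positive and negative parts of $\Delta$ in turn.

If $\Delta=k\ge1$, then $[1,\Lambda]$ consists of a negative interval, an interval of length $k$ and a positive interval. The middle one is balanced, by maximality and Lemma \ref{lem:key}(ii). Hence $\PP(\Delta=k)\le(1-u)\tilde p(u)^2b_ku^k$. Summing over dyadic blocks with Lemma \ref{lem:balanced},
\[
\EE\Delta^+\le\frac{C}{Ng_N^2}\sum_{n=1,2,4,\dots}n^{-\gamma/5}(ng_n)^2e^{-n/N}\le CN^{1-\gamma/5}.
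\]
In the last step we used $ng_n\le C(n/N)^\gamma Ng_N$ for $n\le N$, and $g_n\le g_N$ for $n>N$.

For the negative part, cut the longest positive suffix at the starting points of all the positive suffixes. The probability that the pieces, read from left to right, have lengths $m_1,\dots,m_i$ is
\[
(1-u)\tilde g(u)\prod_{a=1}^i\PP(\xi=m_a)u^{m_a}.
\]
Since $(1-u)\tilde g(u)=1-\EE u^\xi$, this is also the law of an i.i.d.\ sequence $\xi_1,\xi_2,\dots$ stopped just before its sum exceeds an independent copy of $\Lambda$. Apply Lemma \ref{lem:flock} with $n=N$, and \eqref{eq:fluct} with $T=N^{1.01}$, noting that $\Lambda\le T$ w.o.p. Outside an event of probability $CN^{-\gamma/10}$, one of the following holds.
\begin{itemize}
\item $V\le N^{0.8}$. Then $-\Delta\le V\le N^{0.8}$.
\item The first $N^{0.8}+1$ sites of the suffix contain an odd flock. Then an $\rr$ particle from some $x\le\Lambda-V+N^{0.8}+1$ is alive at time $T$. It hits $Y_y$ for every $y\in(x,\Lambda]$, so $V'<x$ and $-\Delta\le N^{0.8}+1$.
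\end{itemize}
Since $|\Delta|\le\Lambda$, the Cauchy--Schwarz inequality gives $\EE\Delta^-\le N^{0.8}+1+CN^{1-\gamma/20}$. The theorem follows with $\delta=\gamma/20$. $\blacksquare$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:survival}.} By \eqref{eq:index} and Theorem \ref{thm:key}(ii), $d\log\Phi/d\log N=\frac12+O(N^{-\delta})$. So $\Phi(N)\sim\kappa\sqrt N$ for some $\kappa\in(0,\infty)$. Theorems \ref{thm:key}(i) and \ref{thm:taub} give
\begin{equation}\label{eq:pg}
g_n\sim\frac1{\kappa\sqrt{\pi n}},\qquad\sum_{k\le n}p_k\sim2\kappa\sqrt{n/\pi}.
\end{equation}

It remains to compare $\Q(t)$ with $p_n$ for $n$ near $2t$. If $n\ge2t+t^{2/3}$, then w.o.p.\ $X_1(t)<Y_{n+1}(t)$. By the mirror image of Lemma \ref{lem:key}(i),
\begin{equation}\label{eq:local}
\text{w.o.p., $[1,n]$ is $t$-positive if and only if $1\in\cS_t$.}
\end{equation}
In particular, $p_n\le\Q(t)$ up to a negligible error.

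Now let $t\le n\le2t-t^{2/3}$. Let $F$ be the event that $(\lfloor n/2\rfloor,n]$ has a positive suffix of length at least $t^{2/3}$. By \eqref{eq:last} and \eqref{eq:pg}, $\PP(F^c)\le Ct^{1/3}t^{-1/2}$.

Suppose that $F$ occurs and $1\in\cS_t$. We check that $[1,n]$ is then positive, w.o.p. Otherwise, in the system on $[1,n]$, some $\lp$ particle hits $X_1$. It cannot come from the positive suffix, so it starts at some $y\le n-t^{2/3}$. W.o.p.\ the hit occurs before time $t$, while $Y_y$ is strictly to the left of $Y_{n+1}$. It therefore also occurs in the system on $[1,\infty)$, which contradicts $1\in\cS_t$.

By \eqref{eq:local} at time $t/5$, the event $\{1\in\cS_{t/5}\}\supset\{1\in\cS_t\}$ agrees w.o.p.\ with an event that depends only on the letters in $[1,\lfloor n/2\rfloor]$, and so is independent of $F$. Up to a negligible error, we obtain
\[
\Q(t)\le p_n+Ct^{-1/6}\,\Q(t/5).
\]
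Average over $n\in[t,3t/2]$ using \eqref{eq:pg}, and iterate three times starting from $\Q\le1$. This gives $\Q(t)\le Ct^{-1/2}$, and hence $\Q(t)\le p_n+O(t^{-2/3})$.

Finally, average this upper bound over $(2-\varepsilon)t\le n\le2t-t^{2/3}$, and the lower bound over $2t+t^{2/3}\le n\le(2+\varepsilon)t$. Letting $t\to\infty$ and then $\varepsilon\to0$, we get $\Q(t)\sim\kappa/\sqrt{2\pi t}$. $\blacksquare$

\begin{remark}
For random walks, deducing the persistence exponent from the mean position of the maximum is classical; see \cite[Chapter XII]{Fe}. Reflection, together with the independence of the two sides of a surviving particle, is also central to the solution of three-speed ballistic annihilation by Haslegrave, Sidoravicius and Tournier \cite{HST}. Those arguments rest on exact identities. Here the symmetry is only approximate, and Lemmas \ref{lem:crude}--\ref{lem:balanced} are what make it usable.
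\end{remark}

\section{Computation and examples}\label{sec:comp}

We first illustrate the defect, and then compute the two quantities that determine the constant in Theorem \ref{thm:density}.

\begin{example}[Synchronous motion]
Let $\lambda=1$ and replace the paths by $x\pm t$. Let $S_k$ be the number of $\rr$ minus the number of $\lp$ particles in $[1,k]$. The suffix of $[1,n]$ of length $j$ is positive exactly when the reversed walk $i\mapsto S_n-S_{n-i}$ sets a strict record at time $j$. This is the duality of \cite[Lemma 2.1]{LS}. Here $V'$ is the first time at which $S$ attains its minimum on $[0,\Lambda]$, and $\Lambda-V$ is the last such time. So $\Delta\ge0$ is the distance between the two. $\blacktriangle$
\end{example}

\begin{example}[The defect takes both signs]
In the asynchronous model the word $\rr\lp$ is always balanced, so $\Delta=2$. Consider instead $\rr\rr\lp\lp$ on $[1,4]$, and suppose that the first two arrows at these sites are a left arrow at $4$ and a right arrow at $1$. Both like pairs annihilate before $X_1$ or $Y_4$ is hit. The word is then both positive and negative, and $\Delta=-4$. In particular, positivity is not a function of the initial states. $\blacktriangle$
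\end{example}

For $\ell\ge0$ define
\[
f_t(\ell)=\PP(\cS_t\cap[1,\ell]\ne\emptyset),\qquad h_t(\ell)=\PP(|\cS_t\cap[1,\ell]|\text{ is odd}).
\]

\begin{prop}\label{prop:window}
Uniformly over integers $1\le\ell\le t$, and up to negligible errors,
\[
f_t(\ell)=\Q(t)\sum_{k<\ell}g_k\le C\sqrt{\ell/t},\qquad|2h_t(\ell)-f_t(\ell)|\le Ct^{-1/2}\log(2\ell).
\]
Consequently, as $\ell\to\infty$ with $\ell\le t$,
\begin{equation}\label{eq:h}
h_t(\ell)\sim\frac1\pi\sqrt{\frac{\ell}{2t}}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:key}(ii), given $0\in\cS_t$, the points of $\cS_t$ to the left of $0$ form a renewal process. Its step $\xi_t$ is the length of the shortest nonempty $t$-positive suffix of $(-\infty,-1]$. For $k\le t$ all meetings inside $[-k,-1]$ occur before time $t$, w.o.p., so $\PP(\xi_t>k)-g_k$ is negligible. Decomposing according to the leftmost point of $\cS_t$ in $[1,\ell]$ gives
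\[
f_t(\ell)=\Q(t)\sum_{k<\ell}\PP(\xi_t>k).
\]
With Theorem \ref{thm:survival} this proves the first claim.

Let $a_k$ be the conditional expectation of $(-1)^{|\cS_t\cap[-k,-1]|}$ given $0\in\cS_t$. The alternating sum $1-1+1-\cdots$, taken over the points of a finite set, is the indicator that the set has odd size. So $h_t(\ell)=\Q(t)\sum_{k<\ell}a_k$. Summing the renewal equation
\[
a_k=\PP(\xi_t>k)-\sum_{j=1}^k\PP(\xi_t=j)\,a_{k-j}
\]
over $k<\ell$ yields $h_t(\ell)+\EE h_t((\ell-\xi_t)^+)=f_t(\ell)$.

Removing $j$ sites from an interval changes $h_t$ by at most $f_t(j)$. Therefore
\[
|2h_t(\ell)-f_t(\ell)|\le\EE f_t(\min(\xi_t,\ell))\le Ct^{-1/2}\,\EE\sqrt{\min(\xi_t,\ell)}\le Ct^{-1/2}\log(2\ell).
\]
Finally, Theorem \ref{thm:survival} gives $f_t(\ell)\sim\frac{\kappa}{\sqrt{2\pi t}}\cdot\frac{2\sqrt\ell}{\kappa\sqrt\pi}$, and \eqref{eq:h} follows.
\end{proof}

The factor $1/2$ between $h_t$ and $f_t$ is the analogue of Arratia's factor between annihilating and coalescing random walks \cite{Ar}.

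\begin{prop}\label{prop:cluster}
Let $D_s$ be the number of sites $y$ with $X_y(s)=0$. Then $\PP(D_s>0)=O(s^{-1/2})$, and
\[
\EE\sqrt{D_s}\sim\frac{\Gamma(1/4)}{2\sqrt{2\pi}}\,s^{-1/4}.
\]
\end{prop}

\begin{proof}
Run time backwards from $s$, and follow the largest site whose right path ends at or to the left of $0$. This site decreases by one at each right arrow located at it. The same holds with $-1$ in place of $0$. Thus $D_s$ has the law of a rate-two symmetric simple random walk started at $1$ and absorbed at $0$.

Let $Z_s$ be the unabsorbed walk started at $0$. By reflection, $\PP(D_s=k)=\PP(Z_s=k-1)-\PP(Z_s=k+1)$ for $k\ge1$. This gives the first claim. Summation by parts and the local limit theorem give
\[
\EE\sqrt{D_s}=\sum_{j\ge0}\PP(Z_s=j)\Big(\sqrt{j+1}-\sqrt{(j-1)^+}\Big)\sim\int_0^\infty\frac{e^{-y^2/4s}}{\sqrt{4\pi s}}\,\frac{dy}{\sqrt y},
\]
and the integral equals $\Gamma(1/4)s^{-1/4}/(2\sqrt{2\pi})$.
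\end{proof}

\section{Application: asynchronous ballistic annihilation on $\Z$}\label{sec:app}

We now return to the system on $\Z$ and prove the two parts of Theorem \ref{thm:density}.

\subsection{The density}

By Lemma \ref{lem:key}(iii), the free $\rr$ particles at time $t$ are those starting in $\cS_t$, and they disappear only in pairs that share a path. Each site holds at most one particle. Hence
\begin{equation}\label{eq:parity}
x\text{ holds an $\rr$ particle at time }t\iff\#\{z\in\cS_t:X_z(t)=x\}\text{ is odd}.
\end{equation}
Both $\cS_t$ and the paths depend on the right arrows. We show that they are nevertheless almost independent.

\medskip
\noindent\textbf{Proof of the first part of Theorem \ref{thm:density}.} Let $t_1=\lfloor t^{0.9}\rfloor$ and $K=\Z\cap[t,t+\sqrt t]$. For $x\in K$, let $J_x$ be the set of $y$ such that the right path started from $y+t_1$ at time $t_1$ is at $x$ at time $t$. This is an interval, possibly empty, and $|J_x|$ has the law of $D_{t-t_1}$. By \eqref{eq:fluct} and Lemma \ref{lem:coal}(i), the following hold w.o.p.
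\begin{itemize}
\item[(a)] All the $J_x$, $x\in K$, lie in $[-t^{0.55},t^{0.55}]$, and at most $t^{0.01}$ of them are nonempty.
\item[(b)] The paths that define them stay in the strip $\Sigma=\{(y,s):t_1<s\le t,\ |y-s|\le2t^{0.55}\}$.
\item[(c)] $|X_z(t_1)-t_1-z|\le t^{0.46}$ for all $|z|\le t$.
\end{itemize}
By (a) and (b), the family $(J_x)_{x\in K}$ agrees w.o.p.\ with a function of the right arrows in $\Sigma$. Resample those arrows, and let $\cS_t'$ be the resulting set of potential survivors. It has the law of $\cS_t$, and up to negligible errors it is independent of $(J_x)$.

Put $W=(-t^{0.6},t^{0.6})$ and $W'=[t^{0.6},t^{0.8}]$. W.o.p., the paths $X_y$ with $y\in W'$ stay to the right of $\Sigma$. By Lemma \ref{lem:key}(i), $\cS_t$ and $\cS'_t$ then agree on $W'$.

Suppose that they contain a point $y\in W'$. By Lemma \ref{lem:key}(ii), a site $z\in W$ is a potential survivor exactly when $[z,y-1]$ is $t$-positive. W.o.p.\ this is decided before time $t_1$, and so it is not affected by the resampling. Hence $\cS_t$ and $\cS_t'$ agree on $W$, unless one of them meets $W$ but not $W'$. By Proposition \ref{prop:window}, the probability of this exception is at most
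\[
2\big(f_t(|W|+|W'|)-f_t(|W'|)\big)\le Ct^{-1/2}\,t^{0.6}\,t^{-0.4}=Ct^{-0.3},
\]
where $|W|$ and $|W'|$ count lattice sites. By (a), it affects an expected number $O(t^{-0.29})$ of sites $x\in K$.

Suppose now that the two sets agree on $W$. By (c) and the ordering of paths,
\[
\{z\in\cS_t:X_z(t)=x\}=\cS_t'\cap J_x,
\]
unless $J_x$ is nonempty and $\cS'_t$ has a point within $t^{0.46}$ of one of its endpoints. By (a), independence and Proposition \ref{prop:window}, the expected number of such $x\in K$ is at most $Ct^{0.01}(t^{0.46}/t)^{1/2}=Ct^{-0.26}$.

The density of $\rr$ particles is $\rho(t)/2$. Summing \eqref{eq:parity} over $x\in K$ and dividing by $|K|$, we find
\[
\tfrac12\rho(t)=\EE\,h_t(D_{t-t_1})+O(t^{-0.76}).
\]
For fixed $M$, the values $1\le D_{t-t_1}\le M$ contribute $O(t^{-1})$ to this expectation, and the values above $t$ contribute a negligible amount. So \eqref{eq:h} and Proposition \ref{prop:cluster} give
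\[
\rho(t)\sim\frac{2}{\pi\sqrt{2t}}\cdot\frac{\Gamma(1/4)}{2\sqrt{2\pi}}\,t^{-1/4}=\frac{\Gamma(1/4)}{2\pi^{3/2}}\,t^{-3/4}.\qquad\blacksquare
\]

\subsection{The domains}

The second length scale follows quickly from the same estimates.

\medskip
\noindent\textbf{Proof of the second part of Theorem \ref{thm:density}.} Living particles keep their order. So by \eqref{eq:fluct}, an $\lp$ particle in $[0,t)$ at time $t$ is w.o.p.\ at distance more than $t$ from every $\rr$ particle to its right. Thus $[0,t)$ contains w.o.p.\ at most one site of the kind counted by $\omega(t)$, and $\omega(t)\le C/t$.

For the lower bound let $\ell=\lfloor t\rfloor$. Suppose that $|\cS_t\cap[1,\ell]|$ is odd, and that $\cS_t$ has no point outside $[1,\ell]$ within distance $t^{0.6}$ of it. Then w.o.p.\ an $\rr$ particle from $[1,\ell]$ is alive at time $t$. By Proposition \ref{prop:window}, this has probability at least $h_t(\ell)-2f_t(\lceil t^{0.6}\rceil)-o(1)\ge c$.

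By Lemma \ref{lem:key}(i) and \eqref{eq:fluct}, the survival of such a particle is w.o.p.\ determined by the letters in $[-t,4t]$. The mirror image of this event about the point $-2\ell$ depends, w.o.p., on a disjoint set of letters. So with probability at least $c$, a fixed interval of length $O(t)$ contains at time $t$ an $\lp$ particle with an $\rr$ particle to its right. It then contains a site counted by $\omega(t)$, and $\omega(t)\ge c/t$. $\blacksquare$

\begin{remark}
We have treated the lattice model, in which particles jump only forwards. The prediction of \cite{BRK} is also made for Brownian particles with drift. There Lemma \ref{lem:key}(ii) is no longer exact, and we do not cover that case. The exponent $3/4$ is also predicted \cite{FKB} for the interfaces of the 3-color cyclic particle system \cite{BG}, which is known to cluster \cite{FL}. In that model two like particles produce one of the opposite type, so the paths behind them can be hit by newly created particles. Our argument does not determine its clustering rate.
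\end{remark}

\end{document}
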